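\documentclass[12pt,letterpaper]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=1in, bottom=1in, left=1in, right=1in]{geometry}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{question}[proposition]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\bdry}{\partial}

\begin{document}
\title[Hilbert's tenth problem and the solvable filtration]{Hilbert's tenth problem and the solvable filtration of knot concordance.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cochran, Orr and Teichner filtered the knot concordance group by subgroups $\F_h$ indexed by half-integers. Membership in $\F_0$ and in $\F_{0.5}$ can be decided from a Seifert matrix. We prove that no algorithm decides membership in $\F_h$ when $h=2.5$ or $h\ge 3.5$, and that $\F_n/\F_{n.5}$ has unsolvable word problem for every $n\ge2$. The proof encodes a Diophantine equation in a knot in a homology sphere, and then moves that knot into $S^3$ by a handlebody construction of Davis. As an application we show that for these $h$ every computable system of obstructions to $h$-solvability is incomplete.
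\end{abstract}

\maketitle

\section{Introduction and statement of main results.}

In \cite{COT03}, Cochran, Orr and Teichner approximated the question of whether a knot is slice by an infinite sequence of questions, which together make up the solvable filtration. The first two are settled by a calculation with a Seifert matrix. In this paper we ask whether the later ones can be settled by any calculation at all. We find that, with at most four exceptions, they cannot. Given a Diophantine equation, we build a knot which lies in a prescribed term of the filtration exactly when the equation has an integer solution. The knot is assembled in a homology sphere and is carried to $S^3$ by an idea of Davis \cite{Davis}.

Recall that a knot in $S^3$ is \emph{slice} if it bounds a locally flat disk in $B^4$, and that knots modulo slice knots form the concordance group $\C$. No algorithm is known which recognizes slice knots; see \cite{Manolescu} for a recent survey. Several related problems about links are NP-hard, by work of de Mesmay, Rieck, Sedgwick and Tancer \cite{dMRST}. The solvable filtration is a sequence of subgroups
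$$
\dots\le \F_{n+1}\le \F_{n.5}\le \F_n\le\dots\le \F_{0.5}\le \F_0\le \C,
$$
whose definition appears in Section \ref{sect:defn}. Knots in $\F_h$ are called \emph{$h$-solvable}. Each quotient $\F_n/\F_{n.5}$ has infinite rank \cite{CHL09}. The known arguments show that carefully constructed knots are nontrivial in these quotients, but they do not tell us what to do with a knot which is handed to us.

\begin{question}\label{quest:main}
For which $h$ is there an algorithm which decides, given a diagram of a knot $K$, whether $K\in\F_h$?
\end{question}

The subgroup $\F_0$ is the kernel of the Arf invariant and $\F_{0.5}$ consists of the algebraically slice knots \cite{COT03}. Levine's invariants \cite{Levine69}, made effective by Livingston \cite{Livingston}, decide algebraic sliceness. So there is an algorithm for $h=0$ and for $h=0.5$. We have found no answer in the literature for any other value of $h$. Our main result answers Question \ref{quest:main} for all but four of them.

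\begin{theorem}\label{thm:main}
Let $h=2.5$ or $h\ge3.5$. There is no algorithm which decides, given a diagram of a knot $K$ in $S^3$, whether $K$ is $h$-solvable.
\end{theorem}

Matiyasevich \cite{Mat70} proved that no algorithm decides whether an integer polynomial in several variables has an integer zero. Thus Theorem \ref{thm:main} follows from the more precise result below.

\begin{theorem}\label{thm:reduction}
Let $n\ge2$ be an integer. There is an algorithm which takes an integer polynomial $f$ and produces a diagram of a knot $K_f\in\F_n$ with the following properties.
\begin{enumerate}
\item If $f$ has no integer zero, then $K_f\notin\F_{n.5}$.
\item If $f$ has an integer zero, then $K_f\in\F_{n.5}$. If also $n\ge3$, then $K_f\in\F_{n+1}$.
\end{enumerate}
In particular, no algorithm decides whether an $n$-solvable knot is trivial in $\F_n/\F_{n.5}$.
\end{theorem}

We do not settle the cases $h=1$, $1.5$, $2$ and $3$. Nor do we settle whether sliceness is decidable, since we do not show that any of the knots $K_f$ is slice.

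The unknowns of the equation come from slice disks. A knot of the form $B\#-B$ has a family of slice disks indexed by an integer $d$, obtained by twisting one summand in the manner of Zeeman \cite{Zeeman}. For a suitable $B$ there are loops $u$ and $w$ such that $w=du$ in the Alexander module of the $d$'th disk. The constraints come from a satellite operation which tests whether one loop is a multiple of another. When $n\ge3$, products arise by letting the unknowns at one depth of the derived series act on those at the next. The main work is to extract integers from an arbitrary $4$-manifold, which need not resemble the ones we build.

This calls for many nested satellite operations, along curves which we specify only as words in a fundamental group. We make no attempt to control the ambient manifold, and so we end up with a knot in some homology sphere. Here we use the key idea of \cite{Davis}. By repeatedly enlarging a handlebody around the knot, one pushes the rest of the homology sphere arbitrarily deep into the derived series. It can then be separated from the knot by surgeries which the filtration does not see. We observe that this can be done by an algorithm.

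Our obstructions are the $\rho$-invariants of \cite{COT03}. Playing them against the Cheeger-Gromov bound is an idea of Cochran-Teichner \cite{CT07}, and we need the explicit bound of Cha \cite{Cha16}. Tracking curves through iterated satellites with unlocalized Blanchfield pairings is the method of Leidy \cite{Leidy} and Cochran-Harvey-Leidy \cite{CHL09}. Cancelling a knot against its mirror image along two curves appears in Cochran-Davis \cite{CD15}, and the dependence of a satellite on its curve was studied by Franklin \cite{Franklin}.

As an application we obtain the following. Its second part uses a further result of \cite{Davis}.

\begin{theorem}\label{thm:application}
Let $h=2.5$ or $h\ge3.5$.
\begin{enumerate}
\item The set of diagrams of knots which are not $h$-solvable is not recursively enumerable.
\item If $h$ is an integer and $P$ is any pattern of winding number $\pm1$, then no algorithm decides, given $K$, whether the satellite $P(K)$ is $h$-solvable.
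\end{enumerate}
\end{theorem}

\subsection{Outline of the paper}

In Section \ref{sect:defn} we recall the filtration, reduce the problem from knots in $S^3$ to closed $3$-manifolds, and collect the tools we need. In Section \ref{sect:gadgets} we introduce two companion knots, called probes and counters, and determine how they behave in any solution. In Section \ref{sect:proof} we assemble them to prove Theorem \ref{thm:reduction}. Section \ref{sect:app} contains the proof of Theorem \ref{thm:application}.

For a first reading we suggest Definition \ref{defn:tower} and the statements of Propositions \ref{prop:transfer}, \ref{prop:marked solution} and \ref{prop:filling}--\ref{prop:counter}. These suffice to follow the case $n\ge3$ in Section \ref{sect:proof}.

\section{Homology handles and the solvable filtration}\label{sect:defn}

All manifolds are compact and oriented. Our $4$-manifolds are topological, and our $3$-manifolds are given by triangulations. A \emph{homology handle} is a closed connected $3$-manifold $M$ with $H_1(M)\cong\Z$. For a knot $Q$ in a homology sphere, $E(Q)$ is its exterior and $M_Q$ is its zero surgery. The reversed mirror image $-Q$ has exterior $-E(Q)$, with the same meridian. We write $\Lambda=\Z[t^{\pm1}]$.

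The derived series of a group $G$ is denoted $G^{(j)}$. A loop has \emph{depth $j$} if it lies in the $j$'th derived subgroup of the fundamental group. If $G=\pi_1(W)$ for a $4$-manifold $W$, then $\lambda_j$ is the intersection form on $H_2(W;\Z[G/G^{(j)}])$.

\begin{definition}[Section 8 of \cite{COT03}. See also Definition 2.1 of \cite{Davis}]\label{defn:solvable}
An \emph{$n$-solution} for a homology handle $M$ is a $4$-manifold $W$ with $\bdry W=M$ such that:
\begin{enumerate}
\item $H_1(M)\to H_1(W)$ is an isomorphism.
\item There are classes $p_1,q_1,\dots,p_k,q_k\in H_2(W;\Z[G/G^{(n)}])$ which project to a basis for $H_2(W)$ and satisfy $\lambda_n(p_a,q_b)=\delta_{ab}$ and $\lambda_n(p_a,p_b)=\lambda_n(q_a,q_b)=0$.
\end{enumerate}
It is an \emph{$n.5$-solution} if in addition the $p_a$ lift to classes in $H_2(W;\Z[G/G^{(n+1)}])$ on whose span $\lambda_{n+1}$ vanishes. We call $M$ \emph{$h$-solvable} if it has an $h$-solution. A knot $K$ in $S^3$ lies in $\F_h$ if $M_K$ is $h$-solvable.
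\end{definition}

One usually also asks that $W$ be spin. This is automatic, since the intersection form is even and $H_1(W)$ is torsion free.

Our first proposition is an algorithmic form of the main theorem of \cite{Davis}. Once it is proved we will have no further need to think about $S^3$.

\begin{proposition}\label{prop:transfer}
There is an algorithm which takes a homology handle $M$ and an integer $m\ge1$ and produces a diagram of a knot $K$ in $S^3$ such that, for every $h\le m$, $K\in\F_h$ if and only if $M$ is $h$-solvable.
\end{proposition}

\begin{proof}
Surgery on an embedded generator of $H_1(M)$ exhibits $M$ as $M_L$ for a knot $L$ in a homology sphere $Y$. We recall the construction of \cite[Section 3]{Davis}. Let $U_0$ be a tubular neighborhood of $L$. By a theorem of Smythe \cite{Smythe}, in the form of \cite[Proposition 3.1]{Davis}, there are handlebodies $U_0\subseteq U_1\subseteq\dots\subseteq U_{m+1}$ in $Y$ for which each map $H_1(Y-U_{i+1})\to H_1(Y-U_i)$ is zero. Hence $\pi_1(Y-U_m)$ maps into $\pi_1(Y-L)^{(m)}$.

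By \cite[Proposition 3.2]{Davis} there are curves $\gamma_1,\gamma_1',\dots,\gamma_k,\gamma_k'$ in $Y-U_{m+1}$, with $\lk(\gamma_a,\gamma_a')=1$ and all other pairwise linking numbers zero, such that $U_{m+1}$ lies in a $3$-ball after $0$-surgery on them. These curves bound surfaces in $Y-U_m$. After adding tubes to remove cancelling intersections we have the following.
\begin{enumerate}
\item The curves $\gamma_a$ and $\gamma_a'$ bound embedded surfaces $\Sigma_a$ and $\Sigma_a'$ in $Y-L$. The interiors of the surfaces meet the curves only in one transverse point of $\Sigma_a\cap\gamma_a'$ and one of $\Sigma_a'\cap\gamma_a$ for each $a$.
\item The fundamental group of each surface maps into $\pi_1(Y-L)^{(m)}$.
\item Zero surgery on the curves turns $(Y,L)$ into the connected sum of a pair $(S^3,K)$ with a homology sphere $Y'$.
\end{enumerate}
These conditions have finite certificates. The curves and surfaces are subcomplexes of a subdivision. Condition (2) is witnessed by writing generators as products of iterated commutators and conjugates of relators. Condition (3) is witnessed by a diagram of $K$, a triangulation of $Y'$ and a simplicial isomorphism between subdivisions. The algorithm searches through all such data. We have just seen that the search succeeds.

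Let $V$ be the trace of the surgeries, regarded as a cobordism from $M$ to $M'=M_K\#Y'$. Both ends include by isomorphisms on $H_1$. As in the proof of \cite[Proposition 2.8]{Davis}, push the surfaces into $M\times[0,1]$ to different depths and cap them with the cores of the $2$-handles. The resulting closed surfaces have trivial normal bundles, meet only in dual pairs, and have fundamental groups mapping into $\pi_1(V)^{(m)}$. They form a basis for a complement to the image of the second homology of either end. So for $h\le m$, gluing $V$ or $-V$ to an $h$-solution for one end gives an $h$-solution for the other.

Finally, $Y'$ bounds a contractible $4$-manifold \cite[Corollary 9.3C]{FQ}, so $M'$ is homology cobordant to $M_K$. Gluing on a homology cobordism also preserves $h$-solutions.
\end{proof}

We build homology handles by the usual satellite operation. Let $c$ be a framed oriented circle in a homology handle $M$, joined to the base point by an arc, and let $Q$ be a knot in a homology sphere. To \emph{splice $Q$ along $c$}, replace a tubular neighborhood of $c$ by $E(Q)$. The meridian of $Q$ is glued to the framed longitude of $c$, and the longitude of $Q$ to a meridian of $c$. The result $M(c,Q)$ is a homology handle, in which we write $c$ for the meridian of $Q$. Collapsing $E(Q)$ onto a solid torus gives a map $p\colon M(c,Q)\to M$. The framing of $c$ and its embedding within a homotopy class may always be chosen arbitrarily.

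A group is \emph{PTFA} if it has a finite normal series with torsion free abelian quotients. For a homomorphism $\phi$ defined on $\pi_1(M)$, let $\rho(M,\phi)$ be the von Neumann $\rho$-invariant. Let $\rho_0(Q)$ be its value for $M_Q$ and the abelianization. For knots in $S^3$ this is the integral of the signature function \cite[Proposition 5.1]{COT04}. It is additive, changes sign under mirror image, and has absolute value $4/3$ on the trefoil. We use two theorems.
\begin{itemize}
\item If $\Gamma$ is PTFA with $\Gamma^{(n+1)}=1$ and $\phi\colon\pi_1(M)\to\Gamma$ extends over an $n.5$-solution, then $\rho(M,\phi)=0$ \cite[Theorem 4.2]{COT03}.
\item If $M$ has a triangulation with $\tau$ tetrahedra, then $|\rho(M,\phi)|\le363090\,\tau$ for every $\phi$ \cite[Theorem 1.5]{Cha16}.
\end{itemize}

The next proposition is standard. Compare \cite[Theorem 8.1]{Cochran04} and \cite{CHL09}.

\begin{proposition}\label{prop:splice}
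Suppose that $c$ has depth $j$, and let $\pi=\pi_1(M(c,Q))$.
\begin{enumerate}
\item The group $\pi_1(E(Q))$ maps into $\pi^{(j)}$, and $p$ induces an isomorphism $\pi/\pi^{(j+1)}\cong\pi_1(M)/\pi_1(M)^{(j+1)}$.
\item Let $\phi\colon\pi\to\Gamma$, where $\Gamma$ is PTFA and $\Gamma^{(j+1)}=1$. Then $\rho(M(c,Q),\phi)-\rho(M,\phi)$ equals $\rho_0(Q)$ if $\phi(c)\neq1$ and is zero if $\phi(c)=1$.
\item Let $M=\bdry W$ and $M_Q=\bdry Z$, where both inclusions are isomorphisms on $H_1$. Form $W'=W\cup Z$ by gluing a neighborhood of $c$ to the surgery solid torus of $M_Q$. Then $\bdry W'=M(c,Q)$, its inclusion is an isomorphism on $H_1$, and $H_2(W')=H_2(W)\oplus H_2(Z)$. A homomorphism from $\pi_1(W')$ to a solvable group which kills $c$ also kills $\pi_1(Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The map $p_*$ is onto, and its kernel $R$ is the normal closure of $\pi_1(E(Q))^{(1)}$. The meridian of $Q$ lies in $\pi^{(j)}R$, and so all of $\pi_1(E(Q))$ does. Hence $R\subseteq[\pi^{(j)}R,\pi^{(j)}R]$. The image of $R$ in the solvable group $\pi/\pi^{(j)}$ is therefore perfect, and so trivial. Thus $R\subseteq\pi^{(j)}$, and then $R\subseteq\pi^{(j+1)}$. This proves (1).

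In (2), $\phi$ descends to $\pi_1(M)$ by (1), and on $E(Q)$ it factors through $\Z$. The formula is \cite[Lemma 2.3]{CHL09}. That lemma is stated for knots in $S^3$, but its proof applies here. Gluing $M\times[0,1]$ to $M_Q\times[0,1]$ along a solid torus gives a cobordism whose second homology, twisted or not, comes from the boundary. So both of its signatures vanish.

The homological claims in (3) follow from the Mayer-Vietoris sequence. Since $c$ generates $H_1(Z)$, a homomorphism which kills $c$ sends $\pi_1(Z)$ to a perfect group.
\end{proof}

By (1), a loop of depth $j$ survives any later splices along curves of depth at least $j$. After being pushed off those curves it gives a loop of depth $j$, well defined modulo depth $j+1$, which we denote by the same letter. We write loops of depth $j$ additively, modulo depth $j+1$. The group ring acts on them by conjugation, and loops which appear as coefficients are written multiplicatively. For example $(y^6-1)\alpha$ stands for the commutator $[y^6,\alpha]$.

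\begin{definition}\label{defn:marking}
Let $M^\circ$ be a homology handle triangulated with $\tau$ tetrahedra, and let $(c_1,c_1'),\dots,(c_r,c_r')$ be pairs of curves in $M^\circ$, all disjoint. Set $m=363090\,\tau+2$, and let $J_e$ be the connected sum of $3^em$ right-handed trefoils. To \emph{mark} $M^\circ$ along these pairs is to splice $J_e$ along $c_e$ and $-J_e$ along $c_e'$ for every $e$.
\end{definition}

By a \emph{homology circle} bounded by a homology handle we mean a $4$-manifold with the homology of $S^1$ for which the inclusion of the boundary is an isomorphism on $H_1$.

\begin{proposition}\label{prop:marked solution}
Suppose that $M^\circ$ bounds a homology circle $W^\circ$, and let $G=\pi_1(W^\circ)$. Let $M$ be the result of marking $M^\circ$ along pairs $(c_e,c_e')$ of curves of depth $n$.
\begin{enumerate}
\item $M$ is $n$-solvable.
\item If each $c_e'$ is conjugate to $c_e$ in $G/G^{(n+1)}$, then $M$ is $n.5$-solvable.
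\item If every $c_e$ and $c_e'$ lies in $G^{(n+1)}$, then $M$ is $(n+1)$-solvable.
\end{enumerate}
\end{proposition}

\begin{proof}
As $m$ is even, $J_e$ has Arf invariant zero and so has a $0$-solution $Z_e$. Glue $Z_e$ and $-Z_e$ to $W^\circ$ along $c_e$ and $c_e'$ as in Proposition \ref{prop:splice}(3). Call the result $W$ and let $\Pi=\pi_1(W)$. The groups $\pi_1(\pm Z_e)$ map into $\Pi^{(n)}$. So hyperbolic bases for the $H_2(\pm Z_e)$ lift to $H_2(W;\Z[\Pi/\Pi^{(n)}])$ with the same intersection numbers, and $W$ is an $n$-solution. The same argument proves (3).

For (2), fix $e$ and drop it from the notation. Let $p_1,q_1,\dots$ be a hyperbolic basis for $H_2(Z)$. Multiplication by $t-1$ is a surjection of the finitely generated module $H_1(Z;\Lambda)$, and so is injective. Hence $H_2(Z;\Lambda)\to H_2(Z)$ is onto. Lift the basis to $H_2(Z;\Lambda)$, and let $B(t)$ be the intersection matrix of the lifts. Write $p_a',q_a'$ for the corresponding classes in $-Z$.

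The maps $\pi_1(\pm Z)\to\Pi/\Pi^{(n+1)}$ have abelian image, so they factor through $\Z$. Thus these lifts give two mutually orthogonal families in $H_2(W;\Z[\Pi/\Pi^{(n+1)}])$, with intersection matrices $B(c)$ and $-B(c')$. If $c'=gcg^{-1}$, then the classes $g^{-1}p_a'$ and $g^{-1}q_a'$ have matrix $-B(c)$. So $\lambda_{n+1}$ vanishes on the span of the classes
$$
p_a+g^{-1}p_a',\qquad q_a+g^{-1}q_a'.
$$
In $\Pi/\Pi^{(n)}$ we have $c=1$, and $B(1)$ is hyperbolic. There the classes $q_a$ and $-g^{-1}p_a'$ serve as duals. Doing this for every $e$ shows that $W$ is an $n.5$-solution.
\end{proof}

We close this section with notation for an arbitrary $n.5$-solution $W$ of a homology handle $M$. Let $G=\pi_1(W)$, and let $G_i$ be its rational derived series. That is, $G_0=G$, and $G_{i+1}$ is the kernel of $G_i\to H_1(G_i;\Q)$. Set
$$
\Gamma_i=G/G_i,\qquad \A_i=G_i/G_{i+1}.
$$
Then $\Gamma_i$ is PTFA, $\Gamma_i^{(i)}=1$, and $\Gamma_1=\A_0=\Z$. The torsion free abelian group $\A_i$ is a normal subgroup of $\Gamma_{i+1}$, and $\A_i\otimes\Q=H_1(W;\Q\Gamma_i)$. A loop of depth $i$ in $M$ determines a class in $H_1(M;\Q\Gamma_i)$ and an element of $\A_i$.

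The ring $\Q\Gamma_i$ embeds in its Ore skew field $\K_i$. For $i\ge1$, the groups $H_0$ and $H_1$ of both $M$ and $W$ vanish with coefficients in $\K_i$ \cite[Section 2]{COT03}. By duality $H_*(M;\K_i)=0$. So any $1$-cycle $a$ over $\Q\Gamma_i$ in $M$ bounds a $2$-chain $F$ over $\K_i$, and $\Bl_i(a,b)=F\cdot b$ defines the Blanchfield pairing
$$
\Bl_i\colon H_1(M;\Q\Gamma_i)\times H_1(M;\Q\Gamma_i)\to\K_i/\Q\Gamma_i.
$$
It satisfies $\Bl_i(qa,q'b)=q\Bl_i(a,b)\overline{q'}$, where the bar inverts group elements.

\begin{proposition}[Compare Theorem 6.3 of \cite{CHL09}]\label{prop:isotropic}
Let $1\le i\le n$. If $a$ and $b$ in $H_1(M;\Q\Gamma_i)$ both vanish in $\A_i\otimes\Q$, then $\Bl_i(a,b)=0$.
\end{proposition}

\begin{proof}
By duality $H_3(W;\K_i)=0$, so $H_2(W;\K_i)$ has dimension $\chi(W)=2k$. The $2k$ classes of Definition \ref{defn:solvable} have a nonsingular intersection matrix, and so form a basis. Let $a$ and $b$ bound chains $F_a$ and $F_b$ over $\Q\Gamma_i$ in $W$. By adding to $F_a$ a $\Q\Gamma_i$-linear combination of the basis, we make it orthogonal to the basis. Let $F$ be a chain over $\K_i$ in $M$ bounded by $a$. The cycle $F_a-F$ is orthogonal to the basis and so is nullhomologous. Intersecting it with $F_b$ shows that $F\cdot b=\pm F_a\cdot F_b$, which lies in $\Q\Gamma_i$.
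\end{proof}

\section{Probes and counters}\label{sect:gadgets}

In this section we introduce the two companions from which our examples are made. Set
$$
\Delta(t)=t-1+t^{-1},\qquad N(t)=t^6-1.
$$
The polynomial $\Delta$ is irreducible over $\Q$ and divides $N$ exactly once.

For $s=1$ and $s=3$ fix a knot $B_s$ in a homology sphere whose Alexander module is $\Lambda/(\Delta^s)$, with a generator whose Blanchfield self-pairing is $\Delta^{-s}$. Levine's construction \cite{Levine65} provides such knots. One does $+1$ surgery on a nullhomotopic curve in the exterior of the unknot, chosen so that its lifts to the infinite cyclic cover have linking polynomial $\Delta^s$. A meridian of the curve is the generator, and passing to the mirror image corrects the sign if necessary.

A \emph{probe} is the knot $B_1\#-B_1$. We write $\alpha$ for a loop representing the generator in its first summand. An \emph{unmarked counter} is the knot $B_3\#-B_3$. We write $v$ for a curve representing the generator in its first summand, and $v'$ for the mirror image of $v$ in the second. When one of these knots is spliced along a curve of depth $i-1$, the loops $\alpha$, $v$ and $v'$ have depth $i$.

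\begin{definition}\label{defn:tower}
A \emph{tower of height $n$} is a sequence of homology handles $M_0=S^1\times S^2$, $M_1,\dots,M_n$, $M$ constructed as follows.
\begin{enumerate}
\item For $1\le i\le n$, \emph{stage $i$} produces $M_i$ from $M_{i-1}$. We splice probes and unmarked counters along disjoint curves of depth $i-1$, and then mark the result along the pairs $(v,v')$ of the counters just inserted. Counters may be used only when $i\le n-1$.
\item $M$ is obtained by marking $M_n$ along some pairs of curves of depth $n$, called the \emph{test pairs}.
\end{enumerate}
\end{definition}

Marking turns an unmarked counter into a knot $B\#-B$, where $B$ is $B_3$ with some $J_e$ spliced along $v$. We call this knot a \emph{counter}. Splicing along a nullhomologous curve changes neither the Alexander module nor the Blanchfield pairing. For a counter spliced along $c$ at stage $i$, define loops of depth $i$ by
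$$
u=N(c)^2v,\qquad w=N(c)(v'-v).
$$
Relations in the Alexander module of a companion hold modulo depth $i+1$, by Proposition \ref{prop:splice}(1). So for a probe along $x$ and a counter along $c$ we have
\begin{equation}\label{eq:relations}
x^6\alpha=\alpha,\qquad \Delta(c)u=0,\qquad N(c)u=0.
\end{equation}

Every companion used in stages $1$ through $n$ has the form $B\#-B$. Its zero surgery is the double of $E(B)$, which bounds the homology circle $E(B)\times[0,1]$. In particular each of these companions has $\rho_0=0$. The next proposition says that a counter can be set to any integer.

\begin{proposition}\label{prop:filling}
Choose an integer $d$ for each counter in a tower. Then $M_n$ bounds a homology circle whose fundamental group $G$ has the following properties.
\begin{enumerate}
\item For each counter at stage $i$, $w=du$ in $G^{(i)}/G^{(i+1)}$.
\item If a probe at stage $i$ is spliced along a curve which lies in $G^{(i)}$, then its loop $\alpha$ lies in $G^{(i+1)}$.
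\end{enumerate}
\end{proposition}

\begin{proof}
Consider a counter $B\#-B$. In the Alexander module of $Z=E(B)\times[0,1]$ we have $v'=v$. Now change the identification of $\bdry Z$ with the double of $E(B)$ by a power of the Dehn twist along the torus $\bdry(-E(B))$ in the meridional direction. This conjugates loops in the second summand by a power of the meridian and fixes those in the first. So we may arrange that $v'=t^{6d}v$. Since $t^{6d}-1\equiv dN\pmod{N^2}$ and $N^3v=0$, we get $N(v'-v)=dN^2v$ in the Alexander module of $Z$.

Start with $S^1\times B^3$, and glue on one such $Z$ for each counter and a copy of $E(B_1)\times[0,1]$ for each probe, in order, as in Proposition \ref{prop:splice}(3). The result is a homology circle bounded by $M_n$. For a piece $Z$ added at stage $i$, $\pi_1(Z)$ maps into $G^{(i-1)}$. So relations in its Alexander module hold in $G^{(i)}/G^{(i+1)}$, which gives (1). In the situation of (2), $\pi_1(Z)$ maps into $G^{(i)}$, and $\alpha$ lies in $\pi_1(Z)^{(1)}$.
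\end{proof}

For the rest of this section, $M$ is the top of a tower of height $n$ and $W$ is an \emph{arbitrary} $n.5$-solution for $M$. We use the notation $\Gamma_i$, $\A_i$ and $\Bl_i$ of Section \ref{sect:defn}.

\begin{proposition}\label{prop:pairs}
Let $(c,c')$ be either the pair $(v,v')$ of a counter at stage $i$, or a test pair, in which case set $i=n$. Then $c'\in\Q\Gamma_i\cdot c$ in $\A_i\otimes\Q$.
\end{proposition}

\begin{proof}
Let $S\le\A_i$ consist of the elements whose images in $\A_i\otimes\Q$ lie in $\Q\Gamma_i\cdot c$. Then $S$ is normal in $\Gamma_{i+1}$ and $\A_i/S$ is torsion free. So $\Gamma=\Gamma_{i+1}/S$ is PTFA and $\Gamma^{(i+1)}=1$. The map $\phi\colon\pi_1(M)\to\Gamma$ extends over $W$, so $\rho(M,\phi)=0$.

Let $M'$ be the manifold produced by the marking in which $(c,c')$ takes part, and let $M^\circ$ be the manifold which was marked. We claim that $\rho(M',\phi)=0$. If $i=n$ then $M'=M$. Otherwise $i\le n-1$ and $M'=M_i$. Undo the later splices, last first, using Proposition \ref{prop:splice}(2). The test curves have depth $n\ge i+1$ and are killed by $\phi$. The companions of stages $i+1,\dots,n$ have $\rho_0=0$. So none of these splices changes $\rho$, and the claim follows.

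Applying Proposition \ref{prop:splice}(2) once more,
$$
0=\rho(M^\circ,\phi)+\sum_e\epsilon_e\,\rho_0(J_e).
$$
Here $\epsilon_e\in\{0,\pm1\}$ is zero exactly when $\phi$ kills both or neither of $c_e$ and $c_e'$. Suppose some $\epsilon_e$ is nonzero, and take the largest such $e$. In the notation of Definition \ref{defn:marking}, the sum has absolute value at least $\frac43m(3^e-3^e/2)\ge2m$. This contradicts $|\rho(M^\circ,\phi)|<m$. So every $\epsilon_e$ is zero. Since $\phi$ kills $c$, it kills $c'$.
\end{proof}

Next we compute $\Bl_i$, following Leidy \cite{Leidy}. Suppose that a companion $Q$ is spliced at stage $i$ along a curve which is nonzero in $\A_{i-1}$. Then $\pi_1(E(Q))\to\Gamma_i$ factors through an injection of $\Z$. So the preimage of $E(Q)$ in the $\Gamma_i$-cover of $M_i$ is a union of infinite cyclic covers, and the chains which compute the classical Blanchfield pairing of $Q$ also compute $\Bl_i$. These chains lie over $E(Q)$, so classes from different companions at stage $i$ pair trivially.

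The later splices do not affect this calculation. Their exteriors map trivially to $\Gamma_i$. So wherever a chain crosses a later splicing curve, we may replace a meridional disk by a Seifert surface without changing any intersection number. For a probe along $x\neq0$ and a counter along $c\ne0$, we conclude that
\begin{equation}\label{eq:linking}
\begin{gathered}
\Bl_i(\alpha,\alpha)=\Delta(x)^{-1},\\
\Bl_i(v,v)=-\Bl_i(v',v')=\Delta(c)^{-3},\qquad \Bl_i(v,v')=\Bl_i(v',v)=0.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:probe}
Suppose that a probe is spliced at stage $i$ along a curve $x$ which is nonzero in $\A_{i-1}$.
\begin{enumerate}
\item The loop $\alpha$ is nonzero in $\A_i$.
\item If $y$ has depth $i-1$ and $(y^6-1)\alpha=0$ in $\A_i$, then $y$ is an integer multiple of $x$ in $\A_{i-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The quotient $\Q\Gamma_i/\Q\Gamma_i\Delta(x)$ is a direct sum of copies of $\Q[x^{\pm1}]/(\Delta(x))$, one for each coset of $\langle x\rangle$. In particular it is nonzero, so $\Delta(x)^{-1}\notin\Q\Gamma_i$. Now (1) follows from \eqref{eq:linking} and Proposition \ref{prop:isotropic}.

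In (2), $x$ and $y$ commute in $\Gamma_i$, and the same two facts show that $2-y^6-y^{-6}$ lies in $\Q\Gamma_i\Delta(x)$. If $y^6\notin\langle x\rangle$, then the component of this element at the trivial coset is $2$, which is impossible. So $y^6=x^k$ for some $k$, and $\Delta(t)$ divides $(t^k-1)(t^{-k}-1)$. Hence $k$ is divisible by $6$. As $\A_{i-1}$ is torsion free abelian, $y=x^{k/6}$.
\end{proof}

The remaining two propositions use the following observation. Write $A=\A_{i-1}$, let $\Q(A)$ be the fraction field of $\Q A$, and choose coset representatives $\gamma$ for $A$ in $\Gamma_i$, including $1$. Then $\Q\Gamma_i=\bigoplus_\gamma\gamma\,\Q A$ is contained in the subring $\bigoplus_\gamma\gamma\,\Q(A)$ of $\K_i$. We call the summand with $\gamma=1$ the \emph{identity component}. If $q=\sum_\gamma\gamma q_\gamma\in\Q\Gamma_i$ and $x\in A$ is nontrivial, then the identity component of $q\,\Delta(x)^{-1}\overline q$ is
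\begin{equation}\label{eq:identity}
\sum_\gamma\frac{|\gamma q_\gamma\gamma^{-1}|^2}{\Delta(\gamma x\gamma^{-1})},\qquad\text{where }|g|^2=g\overline g.
\end{equation}
Any finite calculation with such expressions takes place over the unique factorization domain $\Q H$, for some finitely generated subgroup $H\le A$. A nontrivial $x\in H$ is a power of a primitive element of $H$, and $\Delta(x)$ is, up to a unit, a product of distinct cyclotomic polynomials in that element. So $\Delta(x)$ is a nonunit with no repeated prime factor. Moreover $\Delta(x)$ and $\Delta(x')$ are coprime when $x$ and $x'$ are linearly independent.

The purpose of marking a counter is to prevent its loop $u$ from dying.

\begin{proposition}\label{prop:counter}
Suppose that the counters at stage $i$ are spliced along curves $c_1,\dots,c_r$, each nonzero in $\A_{i-1}$. Let $u_1,\dots,u_r$ be their loops $u$. If $g_1,\dots,g_r\in\Q[t^{\pm1}]$ and $\sum_eg_e(c_e)u_e=0$ in $\A_i\otimes\Q$, then $\Delta$ divides every $g_e$. In particular $u_1,\dots,u_r$ are linearly independent over $\Q$.
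\end{proposition}

\begin{proof}
Suppose that $\Delta$ does not divide $g_e$. Drop the index $e$, and abbreviate $\Delta(c)$ to $\Delta$. By Proposition \ref{prop:pairs} there is $q\in\Q\Gamma_i$ such that $\kappa=v'-qv$ vanishes in $\A_i\otimes\Q$. Pair the assumed relation with $\kappa$. The other counters contribute nothing, so Proposition \ref{prop:isotropic} and \eqref{eq:linking} give
$$
g(c)N(c)^2\Delta^{-3}\,\overline q\in\Q\Gamma_i.
$$
The Laurent polynomial $gN^2/\Delta^2$ is coprime to $\Delta$. By B\'ezout's identity in $\Q[c^{\pm1}]$, it follows that $\Delta^{-1}\overline q\in\Q\Gamma_i$. So $q=q_1\Delta$ for some $q_1\in\Q\Gamma_i$.

Now pair $\kappa$ with itself to get
$$
q_1\Delta^{-1}\overline{q_1}-\Delta^{-3}\in\Q\Gamma_i.
$$
Take identity components. By \eqref{eq:identity}, the first term has at most a simple pole at each prime of $\Q H$. The second has a triple pole at any prime dividing $\Delta(c)$. Their difference cannot lie in $\Q H$, and this is a contradiction.
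\end{proof}

Our last proposition is needed only when $n=2$. In it, $t$ denotes the generator of $\Gamma_1$.

\begin{proposition}\label{prop:span}
Let $z$, $z_1$ and $z_2$ be loops of depth $1$. Suppose that probes with loops $\alpha_1$ and $\alpha_2$ are spliced along $z_1$ and $z_2$ at stage $2$. Suppose that in $\A_1\otimes\Q$ the classes $z_1$ and $z_2$ are annihilated by $\Delta(t)$ and are linearly independent over the field $\Q[t^{\pm1}]/(\Delta)$. If
$$
\alpha_1+z^6\alpha_2\in\Q\Gamma_2\cdot(\alpha_1+\alpha_2)
$$
in $\A_2\otimes\Q$, then $z$ is a rational linear combination of $z_1$ and $z_2$ in $\A_1\otimes\Q$.
\end{proposition}

\begin{proof}
There is $q\in\Q\Gamma_2$ such that $(1-q)\alpha_1+(z^6-q)\alpha_2$ vanishes in $\A_2\otimes\Q$. Pair this class with itself, and take the identity component. Write $q_0\in\Q\A_1$ for the identity component of $q$, and $z_{j,k}$ for the image of $z_j$ under the action of $t^k$. By Proposition \ref{prop:isotropic}, \eqref{eq:linking} and \eqref{eq:identity}, there are finitely many $g_k\in\Q H$ with
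$$
\frac{|1-q_0|^2}{\Delta(z_1)}+\frac{|z^6-q_0|^2}{\Delta(z_2)}+\sum_{k\neq0}|g_k|^2\left(\frac1{\Delta(z_{1,k})}+\frac1{\Delta(z_{2,k})}\right)\in\Q H.
$$
If $3$ divides $k$, then $z_{1,k}=z_1^{\pm1}$ and $\Delta(z_{1,k})=\Delta(z_1)$. Every other $z_{j,k}$ is linearly independent of $z_1$ over $\Q$, so every other denominator is coprime to $\Delta(z_1)$. Hence $\Delta(z_1)$ divides
$$
|1-q_0|^2+\sum_{k\ne0,\ 3\mid k}|g_k|^2.
$$
Let $\omega=e^{\pi\sqrt{-1}/3}$, a root of $\Delta$, and let $\chi\colon H\to S^1$ be a character with $\chi(z_1)=\omega$. Applying $\chi$ to the sum above gives a vanishing sum of nonnegative real numbers. So $\chi(q_0)=1$. In the same way, $\chi(z_2)=\omega$ implies that $\chi(q_0)=\chi(z)^6$.

If $z$, $z_1$ and $z_2$ were linearly independent, we could choose $\chi$ with $\chi(z_1)=\chi(z_2)=\omega$ and $\chi(z)^6\neq1$. This contradicts the two equalities just obtained.
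\end{proof}

\section{The proof of Theorem \ref{thm:reduction}}\label{sect:proof}

In this section we assemble probes and counters into a tower which encodes a polynomial $f$. First we put the equation $f=0$ in a normal form. Rewrite it as an equality between two polynomials with positive coefficients, and introduce a new variable for each subexpression. We obtain a finite system $\mathcal S$ in variables $d_1,\dots,d_r$, which has an integer solution exactly when $f$ has an integer zero, and whose equations have the forms
$$
d_i=1,\qquad d_i=d_j+d_k,\qquad d_i=d_jd_k.
$$
Multiplication by a variable equal to $1$ lets us equate or copy variables. So we may assume that $i$, $j$ and $k$ are distinct in each equation.

We will construct a tower of height $n$ whose top $M$ has these two properties.
\begin{enumerate}
\item[(A)] If $\mathcal S$ has a solution, then $M$ is $n.5$-solvable, and is $(n+1)$-solvable if $n\ge3$.
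\item[(B)] If $M$ is $n.5$-solvable, then $\mathcal S$ has a solution.
\end{enumerate}
This suffices. The top of any tower of height $n$ is $n$-solvable, by Propositions \ref{prop:filling} and \ref{prop:marked solution}. The knots $B_1$ and $B_3$ are fixed, each splicing curve will be given by an explicit word, and each marking is computed from the triangulation at hand. So a triangulation of $M$ is computable from $f$. Proposition \ref{prop:transfer} with $m=n+1$ then produces $K_f$.

To \emph{test a loop $\xi$} of depth $n$ will mean to use a nullhomotopic curve and $\xi$ as a test pair. By Proposition \ref{prop:pairs}, a tested loop is zero in $\A_n$ for every $n.5$-solution.

\begin{proof}[Proof of Theorem \ref{thm:reduction} when $n\ge3$]
We begin by restating $\mathcal S$. Introduce a \emph{register} $e$ for each variable and for each equation of $\mathcal S$. A register holds two integers $a_e$ and $b_e$. We identify $d_i$ with the integer $a_i$ in its own register. An equation $d_i=d_jd_k$ with register $e$ becomes the three conditions $a_e=a_j$, $b_e=a_k$ and $a_eb_e=a_i$. Sums are handled in the same way, and $d_i=1$ becomes the condition $1=a_i$. Thus $\mathcal S$ is equivalent to a list of \emph{conditions}
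$$
\ell(a_e,b_e)=a_i,\qquad\text{where } e\neq i\text{ and }\ell(a,b)\in\{1,\ a,\ b,\ a+b,\ ab\}.
$$

\emph{Stage 1.} For each register $e$, splice a counter along a parallel copy of $S^1\times\{pt\}$. Rename its loops $u$ and $w$ as $x_e$ and $y_e$.

\emph{Stage 2.} For each $e$, take two disjoint curves representing $x_e$. Along one splice a probe, with loop $\alpha_e$. Along the other splice a counter, with loops $v_e$, $v_e'$, $u_e$ and $w_e$. Define loops of depth $2$ by $\eta_e=(y_e^6-1)\alpha_e$ and
\begin{gather*}
L_e(1)=u_e,\qquad L_e(a)=(y_e^6-1)N(x_e)v_e,\qquad L_e(b)=w_e,\\
L_e(a+b)=L_e(a)+L_e(b),\qquad L_e(ab)=(y_e^6-1)(v_e'-v_e).
\end{gather*}
Consider the images of these loops in a module on which $y_e$ acts as $x_e^{a_e}$ and in which $w_e=b_eu_e$, for some integers $a_e$ and $b_e$. There $y_e^6-1$ acts as $g(x_e)N(x_e)$, where $g\in\Lambda$ and $g\equiv a_e\pmod N$. So $L_e(a)=g(x_e)u_e$ and $L_e(ab)=g(x_e)w_e$. Since $N(x_e)u_e=0$, we conclude that
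\begin{equation}\label{eq:register}
L_e(\ell)=\ell(a_e,b_e)\,u_e\qquad\text{for each of the five expressions }\ell.
\end{equation}

\emph{Stage 3.} We make a list of \emph{comparisons}, which are pairs $(x,y)$ of loops of depth $2$. For each register we take $(u_e,w_e)$. For each condition $\ell(a_e,b_e)=a_i$ we take
$$
\bigl(u_e+u_i,\ L_e(\ell)+L_i(a)\bigr).
$$
For each comparison $(x,y)$, splice a probe along $x$ and call $(y^6-1)\alpha$ a \emph{signal}. Also splice a probe along each $\eta_e$, and call its loop $\alpha$ a signal. Every signal has depth $3$.

\emph{Stages $4$ through $n$.} At each of these stages, splice a probe along every signal, and replace the signal by the loop $\alpha$ of that probe. After stage $n$ the signals have depth $n$. Form $M$ by testing all of them.

We prove (A). Choose integers $a_e$ and $b_e$ satisfying all of the conditions. Apply Proposition \ref{prop:filling}, setting the first counter of register $e$ to $a_e$ and the second to $b_e$. Let $G$ be the fundamental group of the resulting homology circle. Then $y_e=a_ex_e$ in $G^{(1)}/G^{(2)}$, so $\eta_e\in G^{(3)}$ by \eqref{eq:relations}. By Proposition \ref{prop:filling}(2), the signal coming from $\eta_e$ lies in $G^{(4)}$.

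In $G^{(2)}/G^{(3)}$ we have $w_e=b_eu_e$, so \eqref{eq:register} holds there. Since the conditions are satisfied, in every comparison $(x,y)$ the loop $y$ is an integer multiple of $x$. By \eqref{eq:relations} again, the corresponding signal lies in $G^{(4)}$. Repeated use of Proposition \ref{prop:filling}(2) now puts every tested signal in $G^{(n+1)}$. So $M$ is $(n+1)$-solvable by Proposition \ref{prop:marked solution}(3).

We prove (B). Let $W$ be an $n.5$-solution. Every tested signal is zero in $\A_n$. By Proposition \ref{prop:probe}(1), if the loop $\alpha$ of a probe vanishes then so does the curve along which the probe was spliced. Working back through the stages, every signal of stage $3$ is zero in $\A_3$, and every $\eta_e$ is zero in $\A_2$.

The curve $S^1\times\{pt\}$ generates $\A_0$, so each $x_e$ is nonzero in $\A_1$ by Proposition \ref{prop:counter}. Since $\eta_e=0$, Proposition \ref{prop:probe}(2) provides integers $a_e$ with $y_e=a_ex_e$ in $\A_1$.

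As the $x_e$ are nonzero, Proposition \ref{prop:counter} also applies at stage $2$, and the $u_e$ are linearly independent in $\A_2$. So the first entry of every comparison is nonzero. By Proposition \ref{prop:probe}(2), the second entry is an integer multiple of the first. The comparisons $(u_e,w_e)$ give integers $b_e$ with $w_e=b_eu_e$, and therefore \eqref{eq:register} holds in $\A_2$. The comparison attached to a condition now says that
$$
\ell(a_e,b_e)\,u_e+a_i\,u_i\in\Z\cdot(u_e+u_i).
$$
Since $u_e$ and $u_i$ are independent, $\ell(a_e,b_e)=a_i$. Thus all of the conditions hold, and $\mathcal S$ has a solution.
\end{proof}

When $n=2$ there is no room for a second stage of counters. We use Proposition \ref{prop:span} to do the arithmetic instead.

\begin{proof}[Proof of Theorem \ref{thm:reduction} when $n=2$]
At stage $1$, splice one counter for each variable $d_i$, and again call its loops $x_i$ and $y_i$. To each equation of $\mathcal S$ in three variables assign three loops of depth $1$:
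$$
\begin{array}{llll}
d_i=d_j+d_k:\quad& z=y_i+y_j+y_k,\quad& z_1=x_i+x_j,\quad& z_2=x_i+x_k,\\[2pt]
d_i=d_jd_k:& z=y_i+y_j,& z_1=x_i+x_k,& z_2=x_j-y_k.
\end{array}
$$
Suppose that $y_l=d_lx_l$ for every $l$, where the $d_l$ are integers. If the equation holds, then $z=d_jz_1+d_kz_2$ in the first case and $z=d_iz_1+d_jz_2$ in the second. Conversely, suppose that the $x_l$ are linearly independent and that $z$ is a rational linear combination of $z_1$ and $z_2$. Comparing the coefficients of $x_i$, $x_j$ and $x_k$ shows that the equation holds.

The probes of stage $2$ and the test pairs are as follows.
\begin{enumerate}
\item For each variable, splice a probe along $x_i$ and test the loop $(y_i^6-1)\alpha$.
\item For each equation $d_i=1$, splice a probe along $y_i-x_i$ and test its loop $\alpha$.
\item For each remaining equation, splice probes along $z_1$ and $z_2$, with loops $\alpha_1$ and $\alpha_2$. Use $(\alpha_1+\alpha_2,\ \alpha_1+z^6\alpha_2)$ as a test pair.
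\end{enumerate}

We prove (A). Set the counters to a solution of $\mathcal S$ using Proposition \ref{prop:filling}. As before, the loops tested in (1) and (2) lie in $G^{(3)}$. In (3) we have $z=m_1z_1+m_2z_2$ in $G^{(1)}/G^{(2)}$ for some integers $m_1$ and $m_2$. By \eqref{eq:relations}, in $G^{(2)}/G^{(3)}$,
$$
z_1^{6m_1}(\alpha_1+\alpha_2)=\alpha_1+z_1^{6m_1}z_2^{6m_2}\alpha_2=\alpha_1+z^6\alpha_2.
$$
So the two curves in each test pair are conjugate modulo $G^{(3)}$, and $M$ is $2.5$-solvable by Proposition \ref{prop:marked solution}(2).

We prove (B). Let $W$ be a $2.5$-solution. By \eqref{eq:relations} and Proposition \ref{prop:counter}, the classes $x_i\in\A_1\otimes\Q$ are annihilated by $\Delta(t)$ and are linearly independent over $\Q[t^{\pm1}]/(\Delta)$. By Proposition \ref{prop:probe}, the tests (1) give integers $d_i$ with $y_i=d_ix_i$, and the tests (2) give the equations $d_i=1$.

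Consider a test pair of type (3). The classes $z_1$ and $z_2$ are integer combinations of the $x_l$, and each involves an $x_l$, with coefficient $1$, which the other does not. So they are annihilated by $\Delta(t)$ and are independent over $\Q[t^{\pm1}]/(\Delta)$. By Propositions \ref{prop:pairs} and \ref{prop:span}, $z$ is a rational linear combination of $z_1$ and $z_2$. As we observed above, the corresponding equation holds. So $(d_1,\dots,d_r)$ solves $\mathcal S$.
\end{proof}

\section{Application: incomplete obstructions and satellite operators.}\label{sect:app}

Suppose that we are given a computable sequence of computable tests, each passed by every $h$-solvable knot. Running them all in parallel enumerates the knots which fail one of them. So the first part of Theorem \ref{thm:application} says that some knot outside $\F_h$ passes every test. The second part says that a satellite operator of winding number $\pm1$ never simplifies the decision problem.

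\begin{proof}[Proof of Theorem \ref{thm:application}]
Choose $n$ with $h=n.5$ or $h=n+1$. By Theorem \ref{thm:reduction}, $K_f\notin\F_h$ exactly when $f$ has no integer zero. If the diagrams of knots outside $\F_h$ could be enumerated, then so could the polynomials with no integer zero. The polynomials with an integer zero can certainly be enumerated. Running both lists would decide Hilbert's tenth problem, contrary to \cite{Mat70}. This proves (1).

For (2), Davis \cite[Theorem 1.4]{Davis} proved that a pattern $P$ of winding number $\pm1$ induces a bijection of $\C/\F_h$ for every integer $h\ge0$. So there is a knot $K_0$, depending only on $P$ and $h$, such that $P(K)\in\F_h$ exactly when $K$ and $K_0$ agree in $\C/\F_h$. In particular $P(K\#K_0)\in\F_h$ if and only if $K\in\F_h$. An algorithm as in (2) would therefore contradict Theorem \ref{thm:main}.
\end{proof}

\end{document}
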